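\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\tZ}{\widetilde Z}

\title{The Order of Magnitude for Triple Systems without Tight Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
S\'os and Verstra\"ete asked how many edges an $n$-vertex $r$-uniform hypergraph can have if it contains no tight cycle. B.~Janzer gave a construction with $\Omega(n^{r-1}\log n/\log\log n)$ edges, and Letzter proved the upper bound $O(n^{r-1}(\log n)^5)$. We determine the order of magnitude for $r=3$: the maximum is
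\[
        \Theta\left(\frac{n^2\log n}{\log\log n}\right).
\]
The proof rests on a dichotomy. Either a labelled form of the Moore bound gives a short tight cycle, or there is a sublinear expander in which tight paths can be grown to lengths exceeding the codegree.
\end{abstract}

\section{Introduction}

An $n$-vertex graph without cycles has at most $n-1$ edges. For hypergraphs the corresponding question depends on the notion of a cycle, and it is least understood for tight cycles. A \emph{tight cycle} in an $r$-uniform hypergraph is a cyclic sequence of more than $r$ distinct vertices in which every $r$ consecutive vertices form an edge. Let $f_r(n)$ be the largest number of edges in an $n$-vertex $r$-uniform hypergraph with no tight cycle of any length.

The edges through a fixed vertex show that $f_r(n)\ge\binom{n-1}{r-1}$. S\'os and, independently, Verstra\"ete raised the problem of estimating $f_r(n)$ and asked whether this bound is sharp (see \cite{Verstraete}). Huang and Ma \cite{HuangMa} improved it by a constant factor. B.~Janzer \cite{Janzer} then proved that, for every $r\ge3$,
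\begin{equation}\label{eq:lower}
        f_r(n)=\Omega\left(\frac{n^{r-1}\log n}{\log\log n}\right).
\end{equation}
In the other direction, Sudakov and Tomon \cite{SudakovTomon} used sublinear expansion to obtain $f_r(n)\le n^{r-1}e^{O(\sqrt{\log n})}$. Letzter \cite{Letzter} sharpened their method and proved $f_r(n)=O(n^{r-1}(\log n)^5)$, which to our knowledge is the best published upper bound, also for $r=3$. These results leave the following question open in every uniformity $r\ge 3$.

\begin{problem}\label{prob:order}
What is the order of magnitude of $f_r(n)$?
\end{problem}

We solve Problem~\ref{prob:order} for $r=3$ by showing that Janzer's construction is optimal up to a constant factor.

\begin{theorem}\label{thm:main}
There are constants $C$ and $n_0$ such that every $3$-uniform hypergraph with $n\ge n_0$ vertices and at least $Cn^2\log n/\log\log n$ edges contains a tight cycle. Consequently,
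\[
        f_3(n)=\Theta\left(\frac{n^2\log n}{\log\log n}\right).
\]
\end{theorem}

Our starting point is the work of Xu, Zeng and Zhang \cite{XZZ} on nested cycles. They combine two facts about graphs of polylogarithmic degree. First, the Moore bound gives a cycle of length $O(\log n/\log\log n)$. Second, in an $N$-vertex expander in the sense of Alon, Buci\'c, Sauermann, Zakharov and Zamir \cite{ABSZZ}, a ball $X$ can be grown while avoiding the vertices already used, at a speed governed by its deficiency $\log(N/|X|)$. We use the same two mechanisms. The new difficulty is that our codegree $d$ is only of order $\log n/\log\log n$, while paths across the expander may have length $\log n\log\log n$. A tight path can therefore use up every vertex by which it could be continued.

We resolve this by a dichotomy. If neighbouring pairs tend to be completed to edges by the same vertices, then a Moore-type count produces a tight cycle of length $O(d)$. Otherwise we pass to an expander in which a random walk is rarely offered the same vertex many times. There a self-avoiding random walk reduces the deficiency of the reachable set to $O(d/(\log d)^3)$. We then sprinkle random vertices, and each of $200$ rounds divides the deficiency by $d^{1/200}$. In the end, the sets reached forwards and backwards through complementary sets of vertices must meet, and this closes a tight cycle.

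Several ingredients come from earlier work. Our line systems are a variant of the line-graphs of \cite{SudakovTomon}, and the potential that selects the expander follows Tomon \cite{Tomon}. The use of complementary random sets, and the idea of charging a blocked step to the effect of adding or deleting a random element, are from the rainbow cycle theorem of \cite{ABSZZ}. Lin \cite{Lin} gave a short proof of that theorem by differentiating the expected logarithm of the size of the reachable set, and we use a truncated form of the same functional. Other borrowed ideas are credited where they appear.

There are several related problems. Conlon asked whether $O(n^{r-1+c/\ell})$ edges, with $c=c(r)$, force a tight cycle of a given length $\ell$ divisible by $r$ (see \cite{Janzer,Letzter}). For lengths not divisible by $3$, the Tur\'an density of $3$-uniform tight cycles was found for long cycles by Kam\v cev, Letzter and Pokrovskiy \cite{KLP}, and for $\ell\ge7$ by Bodn\'ar, Le\'on, Liu and Pikhurko \cite{BLLP}. We do not settle Problem~\ref{prob:order} for $r\ge4$: our Moore-type argument uses the fact that deleting one vertex class leaves a graph.

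\section{Preliminaries}

\subsection{Basic notation}

Logarithms are to base $e$. We fix a large absolute constant $K$, let $n\to\infty$, and put
\[
 d:=\left\lceil \frac{K\log n}{\log\log n}\right\rceil,\qquad
 \Lambda:=\log d,\qquad
 \gamma:=\frac1{3\log n},\qquad
 \delta:=e^{-50},\qquad
 B_0:=\frac d{\Lambda^3}.
\]
For large $n$ we have
\begin{equation}\label{eq:scale}
        d\Lambda\ge \tfrac12K\log n\qquad\text{and}\qquad \gamma\ge \frac1{d\Lambda}.
\end{equation}
The letters $c$ and $C$ denote positive constants that may change from line to line. Neither they nor the constants in $O(\cdot)$ depend on $K$.

All hypergraphs live on a set $V$ of $n$ vertices. A \emph{$p$-random set}, denoted by $R_p$, contains each vertex of $V$ independently with probability $p$.

\subsection{Line systems and tight cycles}

A \emph{system} is a $3$-partite $3$-uniform hypergraph with parts $V_1,V_2,V_3$ (indices modulo $3$), together with, for each $i$, a partition of its edges into non-empty classes called \emph{$i$-lines}. We require that all edges of an $i$-line $\ell$ have the same two vertices outside $V_i$. These form the \emph{base} $\bar\ell$. The line \emph{offers} the vertices of
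\[
        \Gamma(\ell):=\{v\in V_i:\bar\ell\cup\{v\}\in\ell\}.
\]
Different lines may have the same base, and lines of different types are regarded as distinct. Two lines of different types share at most one edge, and they \emph{meet} if they share one. A \emph{subsystem} is obtained by deleting edges and discarding empty lines. A system with $N$ edges has at most $3N\le n^3$ lines.

Draw an arc $\ell\to\ell'$ whenever an $i$-line $\ell$ meets an $(i+1)$-line $\ell'$. Each edge gives a directed triangle. The out-neighbours of $\ell$ correspond bijectively to $\Gamma(\ell)$, and so do its in-neighbours. A directed walk $\omega=\ell_0\ell_1\cdots\ell_t$ determines vertices $v_{-1},v_0,\ldots,v_t$ with $\bar\ell_j=\{v_{j-1},v_j\}$, any three consecutive ones forming an edge. We write
\[
        \sigma(\omega):=\{v_1,\ldots,v_t\},\qquad V(\omega):=\bar\ell_0\cup\sigma(\omega),
\]
and call $\omega$ \emph{clean} if $v_{-1},\ldots,v_t$ are distinct.

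For a line $x$ and $A\subseteq V$, let $W_x(A)$ be the set of last lines of clean walks $\omega$ that start at $x$ and satisfy $\sigma(\omega)\subseteq A$. Put
\[
        U_x(A):=\{y: y\in W_x(A\cup\bar y)\}.
\]
Both sets increase with $A$, and $x\in W_x(A)\subseteq U_x(A)$. Reversing the cyclic order of the parts reverses all arcs. We write $U_x^*(A)$ for the corresponding set in the reversed system.

\begin{lemma}[Closing a cycle]\label{lem:closing}
If $U_x(A)\cap U_x^*(V\setminus A)$ contains a line $y\ne x$, then the system contains a tight cycle.
\end{lemma}

\begin{proof}
There are clean walks from $x$ to $y$ and from $y$ to $x$ whose vertices outside $\bar x\cup\bar y$ lie in $A$ and in $V\setminus A$, respectively. Their lengths are positive and sum to a multiple of $3$. So one of them has length at least $2$, which forces $\bar x\cap\bar y=\varnothing$. The closed walk formed by the two walks therefore has at least four vertices and repeats none.
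\end{proof}

The \emph{random walk} moves from a line to a uniformly chosen out-neighbour. The measure $\mu(\ell):=|\ell|/(3N)$ is stationary and gives mass $1/3$ to each type. The time reversal is the random walk of the reversed system. Unless stated otherwise, $\ell_0,\ell_1,\ldots$ denotes the stationary walk. We write $\pi(\omega)$ for the probability that it begins with $\omega$, and $\pi(\cW):=\sum_{\omega\in\cW}\pi(\omega)$ for a family $\cW$ of walks. Let $P$ be the transition operator, let $\|\cdot\|$ and $\|\cdot\|_1$ be the norms of $L^2(\mu)$ and $L^1(\mu)$, and put
\[
        \mathcal D(F):=\E\bigl(F(\ell_0)-F(\ell_1)\bigr)^2,\qquad Z_x(A):=\mu(W_x(A)).
\]

\subsection{Sublinear expanders}

The following notion has the same logarithmic profile as the expanders in \cite{ABSZZ,XZZ}.

\begin{definition}[Expander]
A system with $N\ge 1$ edges and $M$ lines is an expander if every line has between $d/150$ and $2d$ edges, and every set of $\xi M>0$ lines is left by at least $\frac12\gamma N\xi\log(1/\xi)$ arcs.
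\end{definition}

Every set of lines is entered and left by equally many arcs, so this definition is invariant under reversal. In an expander, $\mu$ is within a factor $300$ of the uniform measure on lines. Applying this to a set $X$ and to its complement, we obtain
\begin{equation}\label{eq:iso}
        \Pr(\ell_0\in X,\ \ell_1\notin X)\ge c\gamma\,\mu(X)\log\frac1{\mu(X)}
\end{equation}
for every non-empty set $X$ of lines.

\begin{lemma}[Expander reduction]\label{lem:reduction}
Suppose that a system has $M_0\ge1$ lines, each of size at most $2d$, and at least $dM_0/48$ edges. Then one of its subsystems is an expander.
\end{lemma}

\begin{proof}
Choose a non-empty subsystem, with $N$ edges and $M$ lines, that maximizes $N/M^{1+\gamma}$. Since $M_0^\gamma\le e$, we have $N/M\ge d/(48e)\ge d/150$. By maximality, if $X$ is a set of $\xi M$ lines, then at most $\xi^{1+\gamma}N$ edges have all three of their lines in $X$. Taking for $X$ all lines but one shows that every line has at least $N/M$ edges. For general $X$, the number of edges with a line in $X$ and a line outside $X$ is at least
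\[
        N\bigl(1-\xi^{1+\gamma}-(1-\xi)\bigr)=N\xi(1-\xi^\gamma)\ge\tfrac12\gamma N\xi\log(1/\xi),
\]
because $\gamma\log(1/\xi)\le1$. The triangle of each such edge contains an arc leaving $X$.
\end{proof}

\subsection{Random sets}

We need two standard inequalities. The first is due to Harris.

\begin{theorem}[{\cite[Theorems~2.4 and~2.38]{Grimmett}}]\label{thm:product}
Let $0<p<1$.
\begin{enumerate}[(i)]
\item If $F$ and $G$ are decreasing functions on the subsets of $V$, then $\E[F(R_p)G(R_p)]\ge\E F(R_p)\,\E G(R_p)$.
\item If $\mathcal A$ is an increasing family of subsets of $V$ and $0<a\le1$, then $\Pr(R_{p^a}\in\mathcal A)\ge\Pr(R_p\in\mathcal A)^a$.
\end{enumerate}
\end{theorem}

The next lemma uses the usual race of exponential clocks. The density it requires depends on how often a vertex is presented, and not on the length of the process.

\begin{lemma}[Clock coupling]\label{lem:clock}
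Consider a process with at most $d^2$ steps. At each step, depending on the earlier choices, either the process stops, or a set of at least $d/300$ vertices is presented and a uniformly random member is chosen. Let $k$ be an integer with $3\Lambda\le k\le d/1200$. Then the process can be coupled with a $(1200k/d)$-random set $S$ so that the following holds. Conditionally on any outcome in which no vertex is presented more than $k$ times, $S$ contains all chosen vertices with probability at least $1-1/d$.
\end{lemma}

\begin{proof}
Give each vertex an independent Poisson clock of rate $1$, which runs only while that vertex is being presented. At each step choose the first presented vertex whose clock rings. The choices have the correct law. Conditionally on all of them, the durations of the steps are independent exponential variables with means at most $300/d$.

Let $S$ consist of the vertices whose first ring occurs within $1200k/d$ units of their own time. This is a $p$-random set with $p\le1200k/d$, and we enlarge it independently to the required density. A chosen vertex lies in $S$ unless a sum of at most $k$ durations exceeds $4k\cdot300/d$. By the exponential Markov inequality this has probability at most $2^ke^{-2k}\le d^{-3}$. A union bound completes the proof.
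\end{proof}

\section{Heavy edges and the Moore bound}

A vertex $v\in V_i$ is \emph{popular} at a line $u$ of type other than $i$ if at least $d^{0.95}$ of the $i$-lines meeting $u$ offer $v$. Consider an edge with $i$-line $\ell$ and with vertex $v\in V_i$. For $i'\ne i$, the edge is \emph{$(i,i')$-light} if $v$ is popular at fewer than $\delta d$ of the $i'$-lines meeting $\ell$. It is \emph{$i$-heavy} if it is $(i,i')$-light for neither value of $i'$. An $(i,i')$-light edge remains so in every subsystem containing it.

\begin{lemma}[Labelled Moore bound]\label{lem:moore}
Suppose that a system has $N\ge1$ edges, that all its lines have between $d$ and $2d$ edges, and that for some $i$ at least $N/6$ edges are $i$-heavy. Then it contains a tight cycle.
\end{lemma}

\begin{proof}
We may assume that $i=3$.

\begin{claim}\label{claim:family}
There are an absolute constant $c_2>0$ and a non-empty family $\mathcal F$ of triples $(a,b,J)$, where $a\in V_1$, $b\in V_2$ and $J$ is a $6$-subset of $V_3$, such that every $(a,b,J)\in\mathcal F$ has the following properties.
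\begin{enumerate}[(i)]
\item For every $z\in J$, the triple $abz$ is an edge.
\item Each of $a$ and $b$ can be replaced by at least $\sqrt d$ other vertices without leaving $\mathcal F$.
\item For every $z\in J$, at least $c_2d$ vertices $z'$ satisfy $(a,b,(J\setminus\{z\})\cup\{z'\})\in\mathcal F$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:family}]
There are at most $N/d$ lines of each type. Hence there are at most $4Nd$ triples $(\ell,u_1,u_2)$ in which $\ell$ is a $3$-line and $u_j$ is a $j$-line meeting $\ell$. For each of them count the vertices of $\Gamma(\ell)$ that are popular at both $u_1$ and $u_2$. These counts sum to at least $\delta^2d^2N/6$. By convexity there are at least $cNd^7$ quadruples $(\ell,u_1,u_2,J)$ in which $J$ is a $6$-set of such vertices.

There are at most $64Nd^5$ pairs $(\ell,J)$ with $J\subseteq\Gamma(\ell)$, and each lies in at most $4d^2$ quadruples. So, for an absolute constant $c_1>0$, at least $c_1Nd^5$ pairs lie in at least $2c_1d^2$ quadruples each. For each of these pairs put $(a,b,J)$ into $\mathcal F$, where $\bar\ell=\{a,b\}$. Different pairs give different triples, since lines with the same base offer disjoint sets.

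If $(a,b,J)\in\mathcal F$, then there are at least $c_1d$ lines of type $2$ that have $a$ in their base and at which all of $J$ is popular. At most $4d^{1.05}$ vertices of $V_3$ are popular at any one line. Thus the number of pairs $(a,J)$ occurring in $\mathcal F$ is at most
\[
        \frac{(N/d)(4d^{1.05})^6}{c_1d}=O(Nd^{4.3}),
\]
and the same holds for the pairs $(b,J)$. The number of triples $(a,b,J')$ obtained by deleting one element of $J$ is at most $32Nd^4$.

Put $c_2:=c_1/64$. Whenever some $(a,J)$ or $(b,J)$ lies in at most $\sqrt d+1$ members of $\mathcal F$, or some $(a,b,J')$ lies in fewer than $c_2d$ members, delete these members. In total at most $O(Nd^{4.8})+c_1Nd^5/2$ members are deleted, so the process ends with a non-empty family as required.
\end{proof}

We now build walks $w_0w_1w_2\cdots$ alternating between $V_1$ and $V_2$. Fix a member $(w_0,w_1,J)$ of $\mathcal F$, and split $J$ into three pairs $J_*,A_{-1},A_0$. Suppose that $w_t$, $w_{t+1}$ and $J_*\cup A_{t-1}\cup A_t$ form a member of $\mathcal F$. Using (iii) twice, replace $A_{t-1}$ by a pair $A_{t+1}$ of vertices not yet used on this walk. Then use (ii) to replace $w_t$ by a vertex $w_{t+2}\ne w_t$. We can do this $m:=\lfloor c_2d/3\rfloor$ times, because $2m+6<c_2d$.

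This produces at least $d^{m/2}$ different non-backtracking walks from $w_0$. On each of them the pairs $J_*,A_1,A_2,\ldots$ are disjoint. Both vertices of $J_*$ complete every step of the walk to an edge, and both vertices of $A_t$ complete all three steps of $w_{t-1}w_tw_{t+1}w_{t+2}$.

By \eqref{eq:scale}, $d^{m/2}>n$ if $K$ is large, so two of the walks end at the same vertex. Either one of these two repeats a vertex, or they are distinct paths with the same ends. In both cases we obtain a graph cycle $a_1b_1\cdots a_gb_g$, with $g\ge2$, $a_j\in V_1$ and $b_j\in V_2$, which consists of at most one segment from each of the two walks. Call the ends of the segments \emph{junctions}. There are at most two of them.

Every vertex of the cycle is an inner vertex of exactly one of the paths $Q_j:=a_jb_ja_{j+1}b_{j+1}$. To the at most two paths $Q_j$ with an inner junction, assign distinct vertices $z_j\in J_*$. Every other $Q_j$ lies within one of the segments and so has its own pair $A_t$. No vertex belongs to more than two of these pairs, so Hall's theorem gives them distinct representatives $z_j$. Now $a_1b_1z_1\cdots a_gb_gz_g$ is a tight cycle.
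\end{proof}

\section{Robust connections in light expanders}

An expander is \emph{light} if for each $i$ there is an $i'\ne i$ such that all edges are $(i,i')$-light. This property is invariant under reversal. Until the proof of Theorem~\ref{thm:main} we work in a fixed light expander.

For a walk $\omega=\ell_0\cdots\ell_t$, define
\[
        h_j(\omega):=\max_{T\subseteq V,\ |T|\le j}\bigl|\{\tau:\Gamma(\ell_\tau)\cap T\ne\varnothing\}\bigr|.
\]
In particular, $h_1(\omega)$ is the largest number of times that a single vertex is offered. Lightness enters the argument only through the following estimate.

\begin{lemma}[Repeated offers]\label{lem:offers}
Let $1\le j\le d^{0.01}$ and $t<d^2$, and let $f,g$ be non-negative functions on the lines. Then
\[
 \E\bigl[f(\ell_0)g(\ell_t)e^{6h_j(\ell_0\cdots\ell_t)}\bigr]\le d^{6j}\exp(td^{-0.03})\|f\|\|g\|.
\]
\end{lemma}

\begin{proof}
For $T\subseteq V$, let $D_T$ be the operator that multiplies a function by $e^{18}$ on the lines offering a vertex of $T$, and by $1$ elsewhere.

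\begin{claim}\label{claim:norm}
If $i'=i+1$, $T\subseteq V_i$ and $|T|\le j$, then $\|D_TP\|\le1+d^{-0.03}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:norm}]
Given $F$, let $m(\ell)=PF(\ell)$ and $\operatorname{var}(\ell)$ be the mean and variance of $F$ on the out-neighbours of $\ell$. By stationarity,
\[
        \|F\|^2=\sum_\ell\mu(\ell)\bigl(m(\ell)^2+\operatorname{var}(\ell)\bigr).
\]
For each line $\ell$ offering a vertex of $T$, fix one such vertex $v$. Let $m'(\ell)$ be the mean of $F$ on those out-neighbours of $\ell$ at which $v$ is not popular. The omitted out-neighbours form a proportion at most $150\delta$. By Cauchy--Schwarz, $|m(\ell)-m'(\ell)|\le2\sqrt{150\delta\operatorname{var}(\ell)}$. Since $1200\delta e^{36}\le1$, it follows that
\[
        e^{36}m(\ell)^2\le 2e^{36}m'(\ell)^2+\operatorname{var}(\ell).
\]
Moreover $|\ell|m'(\ell)^2\le2\sum_uF(u)^2$, where $u$ runs over the out-neighbours that were retained. A given line $u$ is retained for at most $jd^{0.95}$ lines $\ell$, and $|u|\ge d/150$. Hence $\sum_\ell\mu(\ell)m'(\ell)^2\le300jd^{-0.05}\|F\|^2$. Altogether $\|D_TPF\|^2\le(1+O(d^{-0.04}))\|F\|^2$.
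\end{proof}

For every walk there are an index $i$ and vertices $z_1,\ldots,z_j\in V_i$, not necessarily distinct and each offered at least once, such that at least $h_j/3$ of the lines offer one of them. Let $a_m$ and $b_m$ be the first and last times at which $z_m$ is offered. Summing over all possibilities gives
\[
 e^{6h_j}\le\sum_i\ \sum_{(a_m\le b_m)_{m\le j}}\ \sum_{z_1,\ldots,z_j\in V_i}\
 \prod_{m=1}^j\one[z_m\in\Gamma(\ell_{a_m})]\,\one[z_m\in\Gamma(\ell_{b_m})]\prod_{\tau=0}^t\kappa_\tau,
\]
where $\kappa_\tau=e^{18}$ if $\ell_\tau$ offers some $z_m$ with $a_m\le\tau\le b_m$, and $\kappa_\tau=1$ otherwise.

Fix $i$ and the times $a_m,b_m$. By reversing the walk and exchanging $f$ and $g$, we may assume that $i'=i+1$. We evaluate the corresponding term of the expectation backwards in time. Multiply $g(\ell_t)$ by all factors attached to times at least $\tau$, sum over the $z_m$ with $a_m\ge\tau$, and take the conditional expectation given $\ell_\tau$. The result is a function $F_\tau$ of $\ell_\tau$ and of the variables $z_m$ with $a_m<\tau\le b_m$. We measure it in the $L^2$ norm given by $\mu$ and counting measure on these variables. The term to be estimated is $\langle f,F_0\rangle$.

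To obtain $F_\tau$, start from $PF_{\tau+1}$, or from $g$ if $\tau=t$, and perform three operations:
\begin{enumerate}[(1)]
\item introduce each variable $z_m$ with $b_m=\tau$, with the factor $\one[z_m\in\Gamma(\ell_\tau)]$;
\item multiply by $\kappa_\tau$;
\item sum each variable $z_m$ with $a_m=\tau$ over $\Gamma(\ell_\tau)$.
\end{enumerate}
Each introduction multiplies the norm by at most $\sqrt{2d}$, and so does each summation, by Cauchy--Schwarz. If $\tau$ is none of $t,a_1,b_1,\ldots,a_j,b_j$, then for fixed values of the variables the step is an operator $D_TP$ as in Claim~\ref{claim:norm}. At the other times we use $\|P\|\le1$ and $\kappa_\tau\le e^{18}$. Thus
\[
        \|F_0\|\le(2d)^je^{18(2j+1)}\exp(td^{-0.03})\|g\|.
\]
There are at most $3d^{4j}$ choices of $i$ and the times, and the lemma follows.
\end{proof}

Put $L:=4\lceil d\Lambda^{10}\rceil$. The next lemma is the standard spectral profile argument (see \cite{GMT}), adapted to a walk of period $3$.

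\begin{lemma}[Partial mixing]\label{lem:mixing}
For all lines $x$ and $y$, we have $P^{L/2}(x,y)\le e^{B_0}\mu(y)$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be supported on lines of one type, with $\|f\|_1=1$ and $\|f\|^2\ge e^{B_0}$. Put $F:=f+Pf+P^2f$, and note that the three summands are supported on different types. Two of the three classes of arcs contribute $\|f\|^2-\|Pf\|^2$ and $\|Pf\|^2-\|P^2f\|^2$ to $\mathcal D(F)$. Since the arcs form triangles, the third class contributes at most twice their sum. Therefore
\[
        \mathcal D(F)\le3\bigl(\|f\|^2-\|P^2f\|^2\bigr).
\]
Let $\theta:=\|f\|^2/12$ and $G:=\max\{F-\theta,0\}$. Then $\|G\|^2\ge\|F\|^2-2\theta\|F\|_1\ge\|f\|^2/2$, and the support of $G$ has measure at most $3/\theta\le e^{-B_0/2}$. Integrating \eqref{eq:iso} over the level sets of $G^2$, and then using Cauchy--Schwarz, we get
\[
        c\gamma B_0\|G\|^2\le\E\bigl|G(\ell_0)^2-G(\ell_1)^2\bigr|\le2\|G\|\sqrt{\mathcal D(F)}.
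\]
As $\gamma B_0\ge\Lambda^{-4}$, we conclude that $\|P^2f\|^2\le(1-c\Lambda^{-8})\|f\|^2$.

Apply this repeatedly, starting from $f_y:=\one_{\{y\}}/\mu(y)$, for which $\|f_y\|^2\le n^3\le e^{d\Lambda}$. Since $P$ is a contraction, we obtain $\|P^{L/4}f_y\|^2\le e^{B_0}$. The same holds for the adjoint $P^*$. Hence
\[
        P^{L/2}(x,y)/\mu(y)=\langle (P^*)^{L/4}f_x,P^{L/4}f_y\rangle\le e^{B_0}.\qedhere
\]
\end{proof}

We can now show that the reachable set has small deficiency. The second half of the proof is a planting argument in the style of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}.

\begin{lemma}[Initial connection]\label{lem:initial}
Let $x$ be a line with distribution $\mu$, independent of $R_{1/5}$. Then $Z_x(R_{1/5})\ge e^{-3B_0}$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Put $j:=\lceil150(L+2)/d\rceil$ and $k_0:=\lceil d^{0.98}\rceil$. Lemma~\ref{lem:offers} with $f=g=1$ gives
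\begin{equation}\label{eq:moment}
        \E e^{6h_j(\ell_0\cdots\ell_t)}\le e^{k_0}\qquad\text{for all }t\le L.
\end{equation}
Run the following self-avoiding walk from $x$. At time $\tau$, let $\beta_\tau$ be the proportion of the vertices offered by the current line that already lie on the walk. Abort if $\beta_\tau>1/2$, or if the walk so far has $h_j>k_0$. Otherwise finish if $\tau=L$, and move on through a uniformly chosen unused offered vertex if $\tau<L$. Write $\nu(\omega)$ for the probability of the outcome $\omega$.

\begin{claim}\label{claim:saw}
Every outcome satisfies $\nu(\omega)\le e^{4h_j(\omega)}\pi(\omega)$, and the probability of aborting is $o(1)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:saw}]
If $\omega$ has length $t$, then
\[
        \frac{\nu(\omega)}{\pi(\omega)}=\prod_{\tau<t}(1-\beta_\tau)^{-1}\le\exp\Bigl(2\sum_{\tau<t}\beta_\tau\Bigr).
\]
Sample $j$ vertices independently and uniformly from $V(\omega)$. Each is offered at time $\tau$ with probability at least $\beta_\tau d/(150(L+2))\ge\beta_\tau/j$. So at least one is offered with probability at least $1-e^{-\beta_\tau}\ge\beta_\tau/2$. Summing over $\tau$ gives $\sum_\tau\beta_\tau\le2h_j(\omega)$, which proves the first assertion.

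By this and \eqref{eq:moment}, the outcomes with $h_j>k_0$ have total probability at most $(L+1)e^{-2k_0}e^{k_0}=o(1)$. For the other aborted outcomes, use Lemma~\ref{lem:clock}, conditionally on $x$, to couple the walk with a $q$-random set $S$, where $q=1200k_0/d=O(d^{-0.02})$. Given such an outcome, with probability at least $1-1/d$ the set $S$ contains a third of the vertices offered by the last line. For a fixed line $\ell$,
\[
        \Pr\bigl(|S\cap\Gamma(\ell)|\ge|\ell|/3\bigr)\le(2q^{1/3})^{|\ell|}\le e^{-d\Lambda/30000}.
\]
By \eqref{eq:scale} this is $o(n^{-3})$ when $K$ is large, and a union bound over the lines completes the proof.
\end{proof}

Let $\mathcal G(x,y)$ be the set of finished outcomes that run from $x$ to $y$. They are clean, have length $L$ and satisfy $h_1\le h_j\le k_0$. Let $R$ be an independent $(1/10)$-random set. On the event that the walk $\omega$ finishes, the triple consisting of its first line, its last line and $R\cup\sigma(\omega)$ has density
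\[
 \rho(x,y,A):=\frac1{\mu(x)\mu(y)}\sum_{\omega\in\mathcal G(x,y)}\nu(\omega)\,10^L\,\one[\sigma(\omega)\subseteq A]
\]
with respect to the product $\lambda$ of $\mu$, $\mu$ and the law of $R$.

\begin{claim}\label{claim:second}
$\int\rho^2\,d\lambda\le e^{2B_0}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:second}]
Expanding the square and using Claim~\ref{claim:saw}, we have
\[
 \int\rho^2\,d\lambda\le e^{4k_0}\sum_{x,y}\sum_{\omega\in\mathcal G(x,y)}\nu(\omega)
 \sum_{\omega'\in\mathcal G(x,y)}\frac{\pi(\omega')}{\mu(x)\mu(y)}10^{|\sigma(\omega)\cap\sigma(\omega')|}.
\]
Fix $\omega$. Let $a$ count those of the first $L/2$ steps of $\omega'$ that choose a vertex of $\sigma(\omega)$, and define $b$ in the same way for the reversal of $\omega'$. Then $10^{|\sigma(\omega)\cap\sigma(\omega')|}\le10^{a+b+2}\le100(100^a+100^b)$.

Consider the term $100^a$. By Lemma~\ref{lem:mixing}, summing over the second half of $\omega'$ contributes a factor at most $e^{B_0}\mu(y)$. For the random walk from $x$, put $\eta_\tau:=|\Gamma(\ell_\tau)\cap\sigma(\omega)|/|\ell_\tau|$. Since $1+99\eta_\tau\le e^{99\eta_\tau}$, successive conditioning shows that $100^a\exp(-99\sum_{\tau<L/2}\eta_\tau)$ has expectation at most $1$. When $h_1\le k_0$, we have $\sum_\tau\eta_\tau\le150Lk_0/d$. Hence
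\[
 \sum_{\omega'\in\mathcal G(x,y)}\frac{\pi(\omega')}{\mu(x)\mu(y)}100^a\le\exp(B_0+15000Lk_0/d).
\]
By reversal the same bound holds for $100^b$. The claim follows, because $k_0\le Lk_0/d=o(B_0)$.
\end{proof}

The triples $(x,y,A)$ with $y\in W_x(A)$ and $Z_x(A)<e^{-3B_0}$ have $\lambda$-measure at most $e^{-3B_0}$, and $\rho$ vanishes unless $y\in W_x(A)$. By Cauchy--Schwarz, the probability that the walk finishes with $Z_x(R\cup\sigma(\omega))<e^{-3B_0}$ is at most $e^{-B_0/2}$. With probability $1-o(1)$ the walk finishes and $\sigma(\omega)$ lies in the set $S$ from the proof of Claim~\ref{claim:saw}. Thus $Z_x(R\cup S)\ge e^{-3B_0}$ with probability $1-o(1)$. Finally, $R\cup S$ is independent of $x$ and is $p$-random for some $p\le1/5$.
\end{proof}

\section{Extension lemmas}

We next show that every set of lines can be left by many short clean walks, and that a sparse random set is enough to supply their vertices. From now on, put
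\[
 s:=\lceil d^{0.02}\rceil,\qquad k:=\lceil\Lambda^2\rceil,\qquad q_0:=\frac{1200k}d,\qquad q:=3q_0,
\]
and
\[
        \psi(u):=u\min\{1,\sqrt s\,\gamma\log(1/u)\}.
\]
For $0<u\le u'\le2/3$ we have, using \eqref{eq:scale} for the second estimate,
\begin{equation}\label{eq:psi}
        \psi(u')\ge\tfrac12\psi(u)\qquad\text{and}\qquad uk/d=o(\psi(u)).
\end{equation}
The first lemma gains a factor $\sqrt s$ over \eqref{eq:iso}. Kwok and Lau \cite{KwokLau} proved a bound of this kind for lazy walks on undirected graphs.

\begin{lemma}[Escape in $s$ steps]\label{lem:escape}
Let $0<\mu(X)\le2/3$. Put $\Phi_t:=\Pr(\ell_0\in X,\ \ell_t\notin X)$ and $\Phi:=\max_{t\le s}\Phi_t$. Then $\Phi\ge c\psi(\mu(X))$.
\end{lemma}

\begin{proof}
We may assume that $\Phi\le\mu(X)/100$. Let $F:=\frac1s\sum_{t=0}^{s-1}P^t\one_X$. By stationarity $\|P^t\one_X-\one_X\|_1=2\Phi_t$, so $\|F-\one_X\|_1\le2\Phi$. Since $0\le F\le1$,
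\[
        \mathcal D(F)=2\langle F,F-PF\rangle=\frac2s\langle F,\one_X-P^s\one_X\rangle\le\frac{2\Phi}s.
\]
For $1/4\le\theta\le3/4$, the set $\{F>\theta\}$ differs from $X$ in measure at most $8\Phi$. Its measure therefore lies between $0.9\mu(X)$ and $1.1\mu(X)$.

Let $\mathcal E$ be the event that one of $F(\ell_0),F(\ell_1)$ lies in $[1/4,3/4]$, or that they differ by at least $1/2$. Then $\Pr(\mathcal E)\le16\Phi+4\mathcal D(F)\le24\Phi$. By \eqref{eq:iso} and Cauchy--Schwarz,
\begin{align*}
 c\gamma\mu(X)\log\frac1{\mu(X)}
 &\le\int_{1/4}^{3/4}\Pr\bigl(F(\ell_0)>\theta\ge F(\ell_1)\bigr)\,d\theta\\
 &\le\E\bigl[\one_{\mathcal E}|F(\ell_0)-F(\ell_1)|\bigr]\le\frac{7\Phi}{\sqrt s}.\qedhere
\end{align*}
\end{proof}

\begin{lemma}[Controlled extension]\label{lem:extension}
Let $x$ be a line and let $0<\mu(X)\le2/3$. There is a family $\cW=\cW(X)$ of walks, none an initial segment of another, with the following properties.
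\begin{enumerate}[(i)]
\item Every $\omega\in\cW$ is clean, starts in $X$, ends outside $X$ and has length at most $s$. Moreover, $h_1(\omega)\le k$ and $\sigma(\omega)\cap\bar x=\varnothing$.
\item $\pi(\cW)\ge c\psi(\mu(X))$.
\item If all walks of a subfamily $\cW'\subseteq\cW$ end at the line $y$, then
\[
 \Pr\bigl(V(\omega)\setminus\bar y\subseteq R_q\text{ for some }\omega\in\cW'\bigr)\ge\frac{\pi(\cW')}{2\mu(y)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation. Let $\cW'$ be a family of clean walks of one common length at most $s$, all ending at $y$ and all having $h_1\le k$. The reversed random walk from $y$ traces $\omega$ with probability $\pi(\omega)/\mu(y)$, and the vertices it then chooses are those of $V(\omega)\setminus\bar y$. So, by Lemma~\ref{lem:clock}, the inequality in (iii) holds for $\cW'$, even with $q_0$ in place of $q$.

In the notation of Lemma~\ref{lem:escape}, fix $t\le s$ with $\Phi_t=\Phi$, and consider the walks of length $t$ from $X$ to its complement. Each uses an arc leaving $X$ at some step. Condition on the arc used at a given step, and reveal the rest of the walk forwards and then backwards. Each revealed vertex is uniform in a set of size at least $d/150$, so a repetition occurs with probability $O(s^2/d)$. Hence the walks that are not clean have measure $O(s^3\Phi_1/d)=o(\Phi)$. We discard them and distinguish two cases.

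Suppose first that the remaining walks with $h_1\le k$ have measure at least $\Phi/3$. Let $\cW$ consist of these walks. Then (iii) holds by the observation.

Otherwise the remaining walks with $h_1>k$ have measure at least $\Phi/3$. Cut each of them at the first time at which $h_1=k$. This gives a family $\cW_0$ of clean walks starting in $X$, none an initial segment of another, with $\Phi/3\le\pi(\cW_0)\le\mu(X)$. Let $Y$ consist of $X$ and of all lines $y$ such that the members of $\cW_0$ ending at $y$ have measure more than $e^{-k}\mu(y)$. Then $\mu(Y)\le2e^k\mu(X)$. By Lemma~\ref{lem:offers} with $j=1$, the members of $\cW_0$ ending in $Y$ have measure at most
\[
        3s\,d^6e^{-6k}\sqrt{\mu(X)\mu(Y)}\le e^{-k}\mu(X)=o(\Phi).
\]
Let $\cW$ consist of the other members of $\cW_0$.

To verify (iii) in this case, put $b:=\pi(\cW')/\mu(y)$, so that $b\le e^{-k}$. Some single length carries at least a $1/s$ proportion of $\pi(\cW')$. By the observation, the event in (iii) has probability at least $b/(2s)$ at density $q_0$. Since $q_0^{1-1/\Lambda}\le eq_0\le q$, Theorem~\ref{thm:product}(ii) shows that its probability at density $q$ is at least
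\[
        \Bigl(\frac b{2s}\Bigr)^{1-1/\Lambda}\ge\frac b{2s}\,e^{k/\Lambda}\ge\frac{bd}{2s}\ge b.
\]

In both cases we finally discard the walks with $\sigma(\omega)\cap\bar x\ne\varnothing$. A random walk chooses a given vertex on one of the first $k$ occasions when it is offered with probability at most $150k/d$. So the discarded measure is at most $300k\mu(X)/d$, which is $o(\Phi)$ by \eqref{eq:psi}. Now (i) holds, (iii) is preserved, and (ii) follows from Lemma~\ref{lem:escape}.
\end{proof}

\section{Scale transfer and proof of the main theorem}

Fix a line $x$, and write $W,U,Z$ for $W_x,U_x,Z_x$. For $B>0$ define the increasing family
\[
        \mathcal A(B):=\{A\subseteq V:\ \mu(U(A))>2/3\ \text{ or }\ Z(A)\ge e^{-B}\}.
\]
A small increase in density reduces the deficiency $B$ by a power of $d$.

\begin{lemma}[Transfer to a smaller deficiency]\label{lem:transfer}
Let $1\le B\le3B_0$ and $1/5\le p_0\le2/5$, and put $B':=Bd^{-1/200}$. Then, uniformly in $x$, $B$ and $p_0$,
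\[
        \Pr\bigl(R_{p_0+1/1000}\in\mathcal A(B')\bigr)\ge\Pr\bigl(R_{p_0}\in\mathcal A(B)\bigr)-o(1).
\]
\end{lemma}

\begin{proof}
Put $\tZ(A):=Z(A)+e^{-B}$ and $\zeta(p):=\E\log\tZ(R_p)$. The function $\zeta$ is increasing and takes values in $[-B,1]$. Hence the integral of $\zeta(p+2q)-\zeta(p-q)$ over $[p_0,p_0+1/1000]$ is at most $3q(B+1)$. Fix $p$ in this interval with
\[
        \Delta:=\zeta(p+2q)-\zeta(p-q)=O(qB).
\]
Let $R$ be $p$-random and let $S,S'$ be $q$-random, all independent. Since $1-1/u\le\log u$,
\begin{equation}\label{eq:delta}
        \E\left[1-\frac{\tZ(R\setminus S')}{\tZ(R\cup S\cup S')}\right]\le\Delta.
\end{equation}
Define the decreasing function
\[
        w(A):=\E_S\frac1{\tZ(A\cup S)},
\]
and, for $\theta>0$, the set
\[
        X_\theta:=\{\ell\in U(R):w(R\cup\bar\ell)>\theta\}.
\]
Let $\cW_\theta:=\cW(X_\theta)$ be given by Lemma~\ref{lem:extension} if $0<\mu(X_\theta)\le2/3$, and let $\cW_\theta$ be empty otherwise. A walk $\omega\in\cW_\theta$ with first line $\ell$ \emph{survives} at level $\theta$ if
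\[
        \ell\in U(R\setminus\sigma(\omega))\qquad\text{and}\qquad w(R\cup V(\omega))>\theta.
\]
Let $\mathcal S_\theta\subseteq\cW_\theta$ be the family of survivors. We bound the survivors and the other walks separately.

\begin{claim}\label{claim:survive}
$\E\int_0^\infty\pi(\mathcal S_\theta)\,d\theta\le50\Delta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:survive}]
Fix $R$ and a line $y$, and let $\mathcal S_\theta(y)$ consist of the survivors at level $\theta$ that end at $y$. Let $\omega$ be one of them, with first line $\ell$. There is a clean walk from $x$ to $\ell$ with all its vertices in $\bar x\cup\bar\ell\cup(R\setminus\sigma(\omega))$. This set is disjoint from $\sigma(\omega)$, so appending $\omega$ gives a clean walk. Hence $y\in W(R\cup V(\omega))$. On the other hand, $y\notin X_\theta$ and $w(R\cup\bar y)\ge w(R\cup V(\omega))>\theta$, so $y\notin U(R)$.

List the walks of $\bigcup_\theta\mathcal S_\theta(y)$ in non-increasing order of $w(R\cup V(\omega))$. Let $\omega^*$ be the first with $V(\omega^*)\setminus\bar y\subseteq S$, if there is one. When $\omega^*$ exists, we have $y\in U(R\cup S)\setminus U(R)$. Given that $V(\omega)\setminus\bar y\subseteq S$, the event $\omega^*=\omega$ is decreasing in the rest of $S$. So Theorem~\ref{thm:product}(i) gives
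\[
        \E_S\left[\frac1{\tZ(R\cup S\cup\bar y)}\,\middle|\,\omega^*=\omega\right]\ge w(R\cup V(\omega)).
\]
By Lemma~\ref{lem:extension}(iii), the probability that $\omega^*$ exists and has $w(R\cup V(\omega^*))>\theta$ is at least $\pi(\mathcal S_\theta(y))/(2\mu(y))$. Integrating over $\theta$, we obtain
\[
 \int_0^\infty\pi(\mathcal S_\theta(y))\,d\theta\le2\mu(y)\,
 \E_S\frac{\one[y\in W(R\cup S\cup\bar y)\setminus W(R\cup\bar y)]}{\tZ(R\cup S\cup\bar y)}.
\]
The set $R\cup\bar y$ is distributed as $R$ conditioned on $\bar y\subseteq R$, an event of probability at least $1/25$. So, after averaging over $R$, we may drop $\bar y$ from the right-hand side at the cost of a factor $25$. Summing over $y$ then gives the bound $50\,\E[1-\tZ(R)/\tZ(R\cup S)]$, which is at most $50\Delta$ by \eqref{eq:delta}.
\end{proof}

\begin{claim}\label{claim:die}
$\E\int_0^\infty\pi(\cW_\theta\setminus\mathcal S_\theta)\,d\theta\le60\Delta$.
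\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:die}]
Fix $R$ and a line $\ell$, and put
\[
 G_0:=\one[\ell\in U(R)]\,w(R\cup\bar\ell),\qquad
 G_1:=\one[\ell\in U(R\setminus S')]\,w(R\cup S'\cup\bar\ell).
\]
Then $G_1\le G_0$. If $\omega\in\cW_\theta\setminus\mathcal S_\theta$ starts at $\ell$ and $\sigma(\omega)\subseteq S'$, then $G_1\le\theta<G_0$. Run the random walk from $\ell$ until it forms a member of $\cW_\theta$ or has length $s$, and couple it with $S'$ by Lemma~\ref{lem:clock}. This shows that the non-survivors starting at $\ell$ have measure at most $2\mu(\ell)\Pr_{S'}(G_1\le\theta<G_0)$. Their contribution to the expected integral is therefore at most $2\mu(\ell)\E(G_0-G_1)$.

Neither $G_0$ nor $G_1$ depends on how $R$ and $S'$ intersect $\bar\ell$. We may thus condition on $\bar\ell\subseteq R\setminus S'$, an event of probability at least $1/30$. On this event $G_0-G_1$ equals
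\[
        \one[\ell\in W(R)]\,w(R)-\one[\ell\in W(R\setminus S')]\,w(R\cup S'),
\]
and this expression is non-negative for all $R$ and $S'$. Summing over $\ell$ gives the bound
\[
        60\,\E\bigl[Z(R)w(R)-Z(R\setminus S')w(R\cup S')\bigr].
\]
Since $w$ is decreasing, replacing $Z$ by $\tZ$ in both places can only increase this. As $\tZ(R)w(R)\le1$, the claim follows from \eqref{eq:delta}.
\end{proof}

Let $\mathcal E$ be the event that $R\in\mathcal A(B)\setminus\mathcal A(B')$, that is,
\[
        \mu(U(R))\le2/3\qquad\text{and}\qquad e^{-B}\le Z(R)<e^{-B'}.
\]
Every $\ell\in W(R)$ has $\bar\ell\subseteq R\cup\bar x$, and adding vertices of $\bar x$ to a set $A$ does not change $W(A)$. Hence $w(R\cup\bar\ell)=w(R)$ for such $\ell$, and so $W(R)\subseteq X_\theta\subseteq U(R)$ whenever $\theta<w(R)$. Put $\phi:=\min\{1,\sqrt s\,\gamma B'\}$. On $\mathcal E$ we have $Z(R)\ge\tZ(R)/2$, so Lemma~\ref{lem:extension}(ii) and \eqref{eq:psi} give
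\[
        \int_0^\infty\pi(\cW_\theta)\,d\theta\ge c\,w(R)\psi(Z(R))\ge\frac c2\,\phi\,\tZ(R)w(R).
\]
We have $\tZ(R)w(R)\le1$, and $\E[\tZ(R)w(R)]\ge1-\Delta$ by \eqref{eq:delta}. Taking expectations and using the two claims, we get $\frac c2\phi(\Pr(\mathcal E)-\Delta)\le110\Delta$. Therefore
\[
 \Pr(\mathcal E)=O\left(\frac{qB}\phi\right)
 =O\left(qB+\frac{q\,d^{1/200}}{\sqrt s\,\gamma}\right)
 =O\left(\frac1\Lambda+\frac{\Lambda^3}{d^{1/200}}\right)=o(1).
\]
The lemma follows, since $p_0\le p\le p_0+1/1000$ and both families are increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is \eqref{eq:lower}. For the upper bound, it suffices to find a tight cycle in every $3$-uniform hypergraph with $n$ vertices and at least $5dn^2$ edges, where $n$ is large.

A random partition of the vertices gives a $3$-partite subhypergraph with at least $2/9$ of the edges, and so with more than $dn^2$ edges. Repeatedly delete all edges through a pair that lies in fewer than $d$ edges. Fewer than $dn^2/2$ edges are lost. Split the edges through each remaining pair into classes of size between $d$ and $2d$. This defines a system with $N\ge1$ edges and at most $3N/d$ lines.

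If at least $N/6$ edges are $i$-heavy for some $i$, then Lemma~\ref{lem:moore} gives a tight cycle. Otherwise at least $N/2$ edges are $i$-heavy for no $i$. There are eight ways to choose an index $i'\ne i$ for each $i$. For one of them, at least $N/16$ edges are $(i,i')$-light for all three values of $i$. Applying Lemma~\ref{lem:reduction} to these edges, we obtain a light expander.

Apply Lemma~\ref{lem:initial} to this expander and to its reversal. By averaging, there is a line $x$ for which $R_{1/5}\in\mathcal A(3B_0)$ holds with probability $1-o(1)$ in both orientations. In each orientation apply Lemma~\ref{lem:transfer} $200$ times, with
\[
        B=3d^{1-m/200}\Lambda^{-3},\qquad p_0=\frac15+\frac m{1000},\qquad m=0,1,\ldots,199.
\]
It follows that $R_{2/5}\in\mathcal A(3\Lambda^{-3})$ with probability $1-o(1)$. Since $e^{-3\Lambda^{-3}}>2/3$ and $W(A)\subseteq U(A)$, every $A\in\mathcal A(3\Lambda^{-3})$ satisfies $\mu(U(A))>2/3$.

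Now let $R$ be a $(1/2)$-random set. Its complement is also $(1/2)$-random. So, with probability $1-o(1)$,
\[
        \mu(U_x(R))>\frac23\qquad\text{and}\qquad\mu(U_x^*(V\setminus R))>\frac23.
\]
The intersection of these two sets has measure more than $1/3\ge\mu(x)$, and hence contains a line other than $x$. Lemma~\ref{lem:closing} gives a tight cycle.
\end{proof}

\end{document}
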